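\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\E}{\mathbb E}
\newcommand{\bL}{\boldsymbol L}
\newcommand{\bs}{\boldsymbol s}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\fc}{\mathfrak c_\theta}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Rea}{Re}

\title{Large genus limit of the $\beta$-topological expansion\\ and high genus triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

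\begin{abstract}
For every $\beta>0$, we find the large genus asymptotics, constant factor included, of the topological expansion of the Airy$_\beta$ process. The result is uniform in the Laplace variables and in a slowly growing number of marked points. We then let the number of points be proportional to the genus. This gives an explicit asymptotic equivalent for the number of triangulations whose genus is proportional to their size, on orientable surfaces, on non-orientable surfaces, and with La Croix's $b$-weights. The proofs use no integrable hierarchy.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Moments of Gaussian matrices are sums over maps, in which the power of the dimension records the Euler characteristic $2-2g$. La Croix \cite{LC} extended this correspondence to the Gaussian $\beta$ ensemble. A map then carries the weight $b^\eta$, where $b=2/\beta-1$ and $\eta$ measures its non-orientability. At $\beta=2$ only orientable maps survive, and at $\beta=1$ every map has weight one. The resulting \emph{$\beta$-topological expansion} is well understood at fixed genus. Gao \cite{Gao} enumerated large triangulations of a given surface. Xu \cite{Xu} wrote each term of the soft-edge limit as a sum of Brownian integrals over multigraphs, and showed for $\beta\ge1$ that these terms add up to the Laplace cumulants of the Airy$_\beta$ process. That paper names the large genus limit as a further direction.

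Physicists expect the large genus limit to be governed by a single eigenvalue that leaves the spectrum \cite{Dav,MSW,GM}. At $\beta=2$ the soft-edge coefficients are the Witten--Kontsevich intersection numbers \cite{Kon}. Their asymptotics were conjectured in \cite{DGZZ}, proved by Aggarwal \cite{Agg}, and refined in \cite{EGGGL,GYZ}; see \cite{MZ} for Weil--Petersson volumes. These arguments draw on the KdV hierarchy or on exact formulas that come from it. For general $\beta$ no such input is available, and the underlying volumes are not even polynomials.

A harder regime arises when the genus is proportional to the size of the map. Budzinski and Louf \cite{BL} used the Goulden--Jackson recursion \cite{GJ} to find the local limit of orientable triangulations with $2n$ faces in this regime, and their number up to a factor $e^{o(n)}$. Asymptotic equivalents are known for one-face maps \cite{EFLW}. For non-orientable triangulations there are exact recursions \cite{BCD}, but we know of no result in this regime even for the exponential order.

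We treat both problems for all $\beta$. Theorem~\ref{thm:vol} is the general $\beta$ counterpart of Aggarwal's theorem, and is new for $\beta\ne2$. Theorem~\ref{thm:tri} counts high genus triangulations up to a factor $1+o(1)$. To our knowledge it is new for every $\beta$, although its orientable case may also be accessible through Kontsevich's formula and the uniform estimates of \cite{GYZ}.

The proof has three ingredients. First, we pass from cumulants to moments, which turns the loop equations into a \emph{linear} recursion with a positive kernel. Second, we compare its solution with an explicit one-eigenvalue integral, using barriers whose error does not accumulate with the genus. As in \cite{Agg}, the number of marked points behaves like a recurrent random walk. Third, we read off the constant from a sum rule which holds for all $\beta$ and reduces to the Airy differential equation.

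\subsection{The volumes and the main results}

Throughout,
\[
\theta=\frac\beta2,\qquad b=\frac1\theta-1,\qquad \nu=1-\theta,\qquad \chi=2g-2+m,
\]
where $g\in\frac12\mathbb Z_{\ge0}$ and $m\ge1$. The pair $(g,m)$ is \emph{stable} if $\chi\ge1$. For $\bL=(L_1,\dots,L_m)\in\mathbb R_{>0}^m$ we write $|\bL|=\sum L_j$. Put
\[
B(L,L',\ell)=\tfrac12\big[(L+L'-\ell)_++(L-L'-\ell)_+-(L'-L-\ell)_+\big]\ge0 .
\]
The volumes $V_{g,m}=V^b_{g,m}$ are defined by
\[
V_{0,3}=1,\qquad V_{1/2,2}=\tfrac b2\max(L_1,L_2),\qquad V_{1,1}=\tfrac1{48}(1+b+5b^2)L_1^2,
\]
and, for $\chi\ge2$ and $J=(L_2,\dots,L_m)$, by
\begin{align}
LV_{g,m}(L,J)={}&\sum_{j\ge2}\int B(L,L_j,\ell)V_{g,m-1}(\ell,J\setminus L_j)\,\ell\dd\ell
+\frac b2\int L(L-\ell)_+V_{g-\frac12,m}(\ell,J)\,\ell\dd\ell\notag\\
&+\frac12\iint(L-\ell-\ell')_+\Big[(1+b)V_{g-1,m+1}(\ell,\ell',J)\notag\\
&\hspace{3.5cm}+\sum V_{g_1,|I|+1}(\ell,I)V_{g_2,|I'|+1}(\ell',I')\Big]\ell\ell'\dd\ell\dd\ell'.\label{eq:V}
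\end{align}
The last sum is over $g_1+g_2=g$ and $I\sqcup I'=J$ with both factors stable. At $b=0$ these are Kontsevich's volumes, whose coefficients are the intersection numbers. Up to normalization, \eqref{eq:V} is the Airy case of the recursions in \cite{CE,St,SSYY}.

Let $T_b(n,g)=\sum b^\eta$, summed over rooted triangulations with $2n$ faces and Euler characteristic $2-2g$. Loops and multiple edges are allowed. Thus $T_0$ counts the orientable triangulations and $T_1$ counts all of them.

With $b^*=-b/(1+b)$, we have $V^b_{g,m}=(-1-b)^{2g}V^{b^*}_{g,m}$ by \eqref{eq:V}, and $T_b(n,g)=(-1-b)^{2g}T_{b^*}(n,g)$ by \cite[Theorem 4.22]{LC}. This exchanges $\beta$ and $4/\beta$. It therefore suffices to treat $\beta\le2$, and \emph{from now on $b\ge0$}. When $b=0$ we take $g$ to be an integer, since the other terms vanish. Set
\[
\fc=\frac{\Gamma(\theta)}{4^\theta\pi}\quad(0<\theta<1),\qquad \mathfrak c_1=\frac1{2\pi}.
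\]

\begin{theorem}[Large genus volumes]\label{thm:vol}
Let $U_1,U_2,\dots$ be independent and uniform on $[-1,1]$. As $g\to\infty$,
\[
V_{g,m}(\bL)\sim\fc\,\theta^{1-2g}\,\Gamma(\chi+\nu)\Big(\frac32\Big)^{\chi+\nu}\,
\frac{2^m\,\E\big(U_1L_1+\dots+U_mL_m\big)_+^{3\chi-m}}{(3\chi-m)!},
\]
uniformly in $1\le m\le g^{1/100}$ and $\bL\in\mathbb R^m_{>0}$. The convergence is locally uniform in $b>0$.
\end{theorem}

For $h\in(0,1)$ put
\begin{equation}\label{eq:param}
u=1-h^2,\qquad A_*=2h-\tfrac43h^3-2u\artanh h,\qquad \lambda=\frac{u}{4(3-2h^2)^{3/2}}.
\end{equation}

\begin{theorem}[High genus triangulations]\label{thm:tri}
Let $n,g\to\infty$ with $g/n$ in a compact subset of $(0,\frac12)$. There is a unique $h\in(0,1)$ with
\begin{equation}\label{eq:h}
\frac{2g-1}{n}=\frac{3A_*}{2h(3-2h^2)}.
\end{equation}
The number $\varsigma^2=\frac n{2g-1}\big(\frac n{2g-1}-1\big)-\frac{u(3-2h^2)}{h^3A_*}$ is positive, and, uniformly,
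\[
\boxed{\;T_b(n,g)\sim\frac{\fc(3-2h^2)}{\pi\varsigma}\sqrt{\frac{A_*}{uh^3}}
\left(\frac{4h^5}{(1+h)^2A_*}\right)^{\nu}\Gamma(2g-1-\theta)\Big(\frac{u}{\theta A_*}\Big)^{2g-1}\lambda^{-n}.\;}
\]
\end{theorem}

The parameter $\lambda$ is the Boltzmann weight of the local limit in \cite{BL}. Comparing $b=0$ with $b=1$, we see that for integer $g$ a uniform triangulation of Euler characteristic $2-2g$ is orientable with probability
\[
\frac{T_0(n,g)}{T_1(n,g)}\sim(1+h)\sqrt{\frac{A_*}{2\pi h^5g}}\;4^{-g}.
\]
In particular $T_1(n,g)$ is also the asymptotic number of non-orientable triangulations.

\subsection{Consequences for the Brownian expansion}

In the notation of \cite[Section 6.3]{Xu}, put
\begin{equation}\label{eq:K}
\cK_{g,m}(\bs)=C_2^m(1+b)^{m-1}\sum_{i=0}^{\lfloor g\rfloor}b^{2g-2i}(1+b)^i\,
\mathbf B^{\rm conn}_{m-1+i,\,2g-2i}[\mu_+\mathfrak c_2\bs].
\end{equation}
Here $C_2$, $\mu_+$ and $\mathfrak c_2$ are the numerical constants of that paper, and the $i$-th term is a sum of Brownian integrals over connected multigraphs of cycle rank $i$. For $\beta\ge1$, the sum $\sum_g\cK_{g,m}(\bs)$ is the joint cumulant of the statistics $\sum_ie^{s_j\mathcal A_i}$, $1\le j\le m$, of the Airy$_\beta$ point process.

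\begin{corollary}\label{cor}
Let $X_j$ be independent centered Gaussian variables with variances $2s_j$. As $g\to\infty$, uniformly in $m\le g^{1/100}$ and $\bs\in\mathbb R_{>0}^m$,
\[
\cK_{g,m}(\bs)\sim\fc\Big(\frac32\Big)^\nu\Big(\frac3{4\theta}\Big)^\chi\frac{\Gamma(\chi+\nu)}{(3\chi)!}\,
\E\Big[(X_1+\dots+X_m)_+^{3\chi}\prod_j\operatorname{sgn}X_j\Big].
\]
For fixed $m$ and $\bs$, the expectation is asymptotic to $\frac12(3\chi)!\,|\bs|^{3\chi/2}/\Gamma(\frac{3\chi}2+1)$. If moreover $b>0$ and $i$ is chosen with probability proportional to the $i$-th term of \eqref{eq:K}, then $i$ is asymptotically normal with mean $2g/(2+b)$ and variance $2gb(1+b)/(2+b)^3$.
\end{corollary}

Thus for $\beta<2$ the dominant multigraphs have cycle rank close to $2\beta g/(2+\beta)$.

\subsection{Further directions}

The exponent $1/100$ is chosen for convenience, and we give no rate of convergence. Theorem~\ref{thm:tri} does not cover the limits $g/n\to0$ and $g/n\to\frac12$. An estimate that is uniform in the first of them would address the conjecture of \cite{GM} on the non-orientable map constants. Other face degrees should require a discrete version of Section~\ref{sec:asym}.

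The paper is organized as follows. Section~\ref{sec:prelim} deforms \eqref{eq:V} by a parameter $u$ and relates it to the Brownian functional and to triangulations. Section~\ref{sec:asym} proves the comparison estimate. Sections~\ref{sec:ident} and~\ref{sec:tri} prove Theorems~\ref{thm:vol} and~\ref{thm:tri}.

\section{Preliminaries}\label{sec:prelim}

\subsection{A positive recursion}

Fix $u\in[0,1)$ and put $h=\sqrt{1-u}$ and $\mu(L)=e^{-hL}-e^{-L}\ge0$. A hat denotes the Laplace transform in all variables. Let
\[
(K\varphi)(L)=\frac u2\int_0^\infty\big(e^{-|L-k|}-e^{-L-k}\big)\varphi(k)\dd k,
\]
and let $K_i$ denote $K$ acting on $L_i$. This is $u$ times the Dirichlet Green operator of $1-\partial^2$. Hence
\begin{equation}\label{eq:Kfacts}
\widehat{K\varphi}(z)=u\,\frac{\hat\varphi(z)-\hat\varphi(1)}{1-z^2},\qquad
K\sinh(t\,\cdot)=\frac u{1-t^2}\sinh(t\,\cdot),
\end{equation}
and $(1-K)^{-1}-1$ has the kernel $\frac u{2h}(e^{-h|L-k|}-e^{-h(L+k)})$.

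Set $v_{0,1}=0$, $v_{0,2}=L_1\delta(L_1-L_2)$ and $v_{1/2,1}=b(\frac12+\mu)$. For stable $(g,m)$ define $v_{g,m}=v^u_{g,m}$ by
\begin{align}
(1-K_1)v_{g,m}(L,J)={}&\sum_{j\ge2}L_j\int B_0(L,L_j,\ell)v_{g,m-1}(\ell,J\setminus L_j)\dd\ell
+\frac b4\int_0^L(L^2-\ell^2)v_{g-\frac12,m}(\ell,J)\dd\ell\notag\\
&+\frac12\iint(L-\ell-\ell')_+\Big[(1+b)v_{g-1,m+1}(\ell,\ell',J)\notag\\
&\hspace{3.5cm}+\sum v_{g_1,|I|+1}(\ell,I)v_{g_2,|I'|+1}(\ell',I')\Big]\dd\ell\dd\ell'.\label{eq:v}
\end{align}
Here $B_0=\frac12[(L+L_j-\ell)_+-(|L-L_j|-\ell)_+]$, and the sum now includes the unstable factors.

For $\chi=1$, denote the right side of \eqref{eq:v} by $\rho_{g,m}$. Direct integration gives
\begin{equation}\label{eq:rho}
\rho_{0,3}=L_1L_2L_3,\qquad \rho_{1/2,2}=L_1L_2\big(V_{1/2,2}+O(1)\big),\qquad \rho_{1,1}=L_1\big(V_{1,1}+O(L_1)\big),
\end{equation}
where the error terms vanish at $u=0$. For $\chi\ge2$, we absorb the unstable factors into the first two terms of \eqref{eq:v}. This replaces $B_0$ by $B$, and replaces $\frac b4(L^2-\ell^2)$ by $bD(L,\ell)$, where
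\[
D(L,\ell)=\tfrac12L(L-\ell)+\int_0^{L-\ell}(L-\ell-r)\mu(r)\dd r .
\]
In particular $v^0_{g,m}=L_1\cdots L_mV_{g,m}$.

\begin{lemma}\label{lem:large}
For stable $(g,m)$, the function $v^u_{g,m}$ is a power series in $u$ with nonnegative coefficients, and
\[
\frac{v^u_{g,m}(\bL)}{L_1\cdots L_m}\le C(1+|\bL|)^{3\chi-m},\qquad
\frac{v^u_{g,m}(\bL)}{L_1\cdots L_m}=h^{-2\chi}V_{g,m}(\bL)+o(|\bL|^{3\chi-m})\quad\text{as }|\bL|\to\infty .
\]
These estimates are locally uniform in $u$.
\end{lemma}

\begin{proof}
Both $K$ and $\mu=e^{-L}(e^{L(1-\sqrt{1-u})}-1)$ have nonnegative coefficients in $u$, which gives the first claim. The others follow by induction from \eqref{eq:rho}. We have $B/L\le1$, $B=0$ for $\ell>L+L_j$, and $D/L=\frac12(L-\ell)+O(1)$. So $V_{g,m}$ is homogeneous of degree $3\chi-m$ and continuous on the closed orthant, and the right side of \eqref{eq:v} satisfies both estimates with $h^{2-2\chi}$ in place of $h^{-2\chi}$. Finally $(1-K)L=h^2L$. Therefore $\varphi\mapsto h^2L^{-1}(1-K)^{-1}(L\varphi)$ is a Markov operator. Apart from an atom at $k=L$, its kernel is at most $C(1+|L-k|)e^{-h|L-k|}$, so it preserves both estimates.
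\end{proof}

\subsection{Loop equations}

For functions $W_{g,m}(x,J)$ with $J=(x_2,\dots,x_m)$, and a parameter $M$, consider the equations
\begin{align}
&(1+b)W_{g-1,m+1}(x,x,J)+\sum W_{g_1,|I|+1}(x,I)W_{g_2,|I'|+1}(x,I')-b\,\partial_xW_{g-\frac12,m}(x,J)\notag\\
&\quad+\sum_{j\ge2}\partial_{x_j}\frac{W_{g,m-1}(x,J\setminus x_j)-W_{g,m-1}(x_j,J\setminus x_j)}{x-x_j}\notag\\
&\qquad=M\frac{W_{g,m}(x,J)-W_{g,m}(1,J)}{x-1}+x\mathbf 1_{(g,m)=(0,1)}.\label{eq:loop}
\end{align}
The first sum is over all splittings. There is at most one solution in formal power series in $M$, with coefficients holomorphic near $x_j=1$, such that $W_{0,1}=-\sqrt x$ at $M=0$. Indeed, each new coefficient is obtained by a division by $2\sqrt x$.

\begin{lemma}\label{lem:loop}
Put $a=(1+2u)^{-1/2}$, $M=2ua^3$ and $x_j=1-a^2+a^2z_j^2$. The solution of \eqref{eq:loop} is
\[
W^M_{0,1}=-a\Big(z+\frac u{z+1}\Big),\qquad
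W^M_{g,m}=(2a^3)^{-\chi}\,\frac{\hat v^u_{g,m}(z_1,\dots,z_m)}{\prod_j2a^2z_j}\quad\text{otherwise.}
\]
\end{lemma}

\begin{proof}
The case $(0,1)$ reduces to $2ua^2=1-a^2$. In the other cases the powers of $a$ cancel. By \eqref{eq:Kfacts}, the terms containing $W_{g,m}$ combine to $-2a(1-K)[zW_{g,m}]$, where $K$ acts on transforms. The cases $(0,2)$ and $(\frac12,1)$ are then the identities
\[
(1-K)\frac1{z+z'}=\frac1{z+z'}\Big(1-\frac u{(z+1)(z'+1)}\Big),\qquad
(1-K)\Big(\frac1z+2\hat\mu(z)\Big)=\frac1z\Big(1-\frac u{(z+1)^2}\Big).
\]
For stable $(g,m)$, equation \eqref{eq:loop} is the transform of \eqref{eq:v}. To see this, note that division by $z^2$ is convolution with $L$, that $z^{-2}(\hat v/z-\hat v')$ is the transform of $\frac12\int_0^L(L^2-\ell^2)v(\ell)\dd\ell$, and that
\[
\frac{e^{-z\ell}/z-e^{-z'\ell}/z'}{z^2-z'^2}=-\iint e^{-zL-z'L'}B_0(L,L',\ell)\dd L\dd L'.\qedhere
\]
\end{proof}

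\subsection{The Gaussian $\beta$ ensemble and the Brownian functional}

Let $\langle\cdot\rangle$ denote expectation under the density proportional to $\prod_{i<j}|\xi_i-\xi_j|^\beta e^{-\theta\sum\xi_i^2/2}$ on $\mathbb R^N$, and let $p_k=\sum\xi_i^k$. La Croix's theorem (see \cite[Section 6.2]{Xu}) states that
\begin{equation}\label{eq:LC}
\theta^{m-1}\operatorname{cum}(p_{k_1},\dots,p_{k_m})=\sum_gN^{|\bk|/2-\chi}\Map_g(\bk).
\end{equation}
Here $\Map_g(\bk)$ is the $b$-weighted number of rooted maps of genus $g$ with face degrees $\bk$, multiplied by $|\operatorname{Aut}\bk|\prod k_j/|\bk|$.

\begin{proposition}\label{prop:trumpet}
For stable $(g,m)$, the function $V_{g,m}$ is symmetric, and
\[
\cK_{g,m}(\bs)=\theta^{1-m}2^{-\chi-m}\int V_{g,m}(\bL)\prod_j\frac{L_je^{-L_j^2/4s_j}}{\sqrt{\pi s_j}}\dd L_j .
\]
\end{proposition}

\begin{proof}
The series $W^G_{g,m}=\sum_{\bk}\Map_g(\bk)\prod x_j^{-k_j-1}+x^{-1}\mathbf 1_{(g,m)=(0,1)}$ satisfy the Gaussian loop equations \cite{CE}. These are \eqref{eq:loop} with right side $xW^G_{g,m}-\mathbf 1_{(g,m)=(0,1)}$. We have $x-2W^G_{0,1}=\sqrt{x^2-4}$. Dividing by this factor and using induction, we get for $(g,m)\ne(0,1)$
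\[
\varepsilon^{3\chi/2+m}\,W^G_{g,m}(2+\varepsilon x_1,\dots,2+\varepsilon x_m)\longrightarrow W^0_{g,m}(x_1,\dots,x_m)\qquad(\varepsilon\downarrow0),
\]
locally uniformly for $x_j\notin(-\infty,0]$. This proves the symmetry.

The function $e^{-L\sqrt x}/\sqrt x$ is the Laplace transform of $e^{-L^2/4s}/\sqrt{\pi s}$. So the positive measures $\varepsilon^{3\chi/2+m}\sum_{\bk}2^{-|\bk|-m}\Map_g(\bk)\delta_{\varepsilon\bk/2}$ converge vaguely, and the density of the limit is $\theta^{m-1}$ times the claimed expression. On the other hand, take $\varepsilon=N^{-2/3}$. By \cite[Theorem 6.4]{Xu},
\[
\varepsilon^{3\chi/2}2^{-|\bk|}\Map_g(\bk)\to2\theta^{m-1}\cK_{g,m}(\bs)\qquad\text{if }\varepsilon\bk/2=\bs+O(\varepsilon)\text{ and }|\bk|\text{ is even.}
\]
Let $b\in[0,1]$. All terms in \eqref{eq:LC} are nonnegative, so the left side is at most a joint moment of the variables $(2\sqrt N)^{-k_j}p_{k_j}$. These moments are bounded for $k_j\asymp N^{2/3}$ by \cite[Corollary 2.10]{GS}. Dominated convergence gives the identity for almost every $\bs$.

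The Airy$_\beta$ cumulant is continuous in $\bs$ and its homogeneous components $\cK_{g,m}$ are nonnegative. They are therefore continuous, by the coefficient extraction in \cite[Lemma 6.3]{Xu}. So the identity holds for all $\bs$. Both sides are polynomials in $b$, so it holds for all $b$.
\end{proof}

\subsection{Triangulations and a sum rule}

The next statement is a $\beta$-version of Kontsevich's matrix Airy equation \cite{Kon}; compare the dualities in \cite{Des}.

\begin{proposition}\label{prop:kon}
The functions $v^u_{g,m}$ are symmetric. For $g\ge1$ and $\chi=2g-1$, as power series in $M$,
\begin{equation}\label{eq:GM}
\mathcal G_\chi(M):=\sum_nT_b(n,g)\,8^{-n}M^{n-\chi}=2^{1-\chi}a^{-3\chi-2}\int_0^\infty v^u_{g,1}(L)e^{-L}\dd L.
\end{equation}
Moreover, as power series in $\varepsilon$,
\begin{equation}\label{eq:sumrule}
\exp\Big(\sum_{(g,m)\text{ stable}}\frac{\varepsilon^\chi\theta^{\chi+1}}{m!}\int V_{g,m}(\bL)e^{-|\bL|}\dd\bL\Big)
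=\sum_{\chi\ge0}\frac{\Gamma(\chi+\frac16)\Gamma(\chi+\frac56)}{2\pi\,\chi!}\Big(\frac{3\varepsilon}2\Big)^\chi .
\end{equation}
\end{proposition}

\begin{proof}
Given $x_1,\dots,x_N$, define the formal series in $\hbar$
\[
\mathcal W_m(J)=\sum_{g,k}\frac{\hbar^{2g-2+m+k}}{k!}\sum_{i_1,\dots,i_k=1}^N\int_{x_{i_1}}^\infty\!\!\cdots\int_{x_{i_k}}^\infty W^0_{g,m+k}(J,y_1,\dots,y_k)\dd y .
\]
The integrals converge because the integrands are $O(y_j^{-3/2})$. Take \eqref{eq:loop} at $M=0$, integrate it over $k$ of the variables in this way, and sum. Each integrated derivative $\partial_{y_j}$ leaves a boundary term. If all $x_i=1$, the result is \eqref{eq:loop} with $M=\hbar N$. By uniqueness, $\mathcal W_m=\sum_g\hbar^{\chi}W^{\hbar N}_{g,m}$ in this case, and so $v^u_{g,m}$ is symmetric. For general $x_i$ and $m=1$ the result is
\begin{equation}\label{eq:W1}
(1+b)\mathcal W_2(x,x)+\mathcal W_1(x)^2-b\mathcal W_1'(x)-\sum_j\frac{\mathcal W_1(x)-\mathcal W_1(x_j)}{x-x_j}=\frac x{\hbar^2}.
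\end{equation}
By symmetry there is a symmetric function $\Theta(x_1,\dots,x_N)$ with $\partial_i\log\Theta=-\theta\mathcal W_1(x_i)$. The total derivative of $\mathcal W_1(x_i)$ in $x_i$ is $\mathcal W_1'(x_i)-\mathcal W_2(x_i,x_i)$. So \eqref{eq:W1} at $x=x_i$ reads
\begin{equation}\label{eq:dunkl}
\hbar^2\mathcal D_i^2\Theta=\theta^2x_i\Theta,\qquad
\mathcal D_i^2\Theta=\partial_i^2\Theta+\theta\sum_{j\ne i}\frac{\partial_i\Theta-\partial_j\Theta}{x_i-x_j},
\end{equation}
where $\mathcal D_i$ is the Dunkl operator of type $A$ with multiplicity $\theta$.

For $N=1$ this is the Airy equation. The unstable terms contribute the factor $x^{-1/4}e^{2\theta x^{3/2}/3\hbar}$ to $\Theta$. At $x=1$ the stable terms contribute the left side of \eqref{eq:sumrule}, with $\varepsilon=\hbar/2\theta$. The right side is the classical asymptotic series of the Airy function $\mathrm{Bi}$. This proves \eqref{eq:sumrule}.

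For general $N$, let $\langle\cdot\rangle_q$ be the Gaussian expectation formally tilted by $e^{\theta qp_3/3}$. Let $\mathcal E(\xi,y)$ be the Dunkl kernel. It satisfies $\mathcal D_i^y\mathcal E=\xi_i\mathcal E$, $\mathcal D_i^\xi\mathcal E=y_i\mathcal E$ and $\mathcal E(\xi,0)=1$, and $\mathcal D^\xi_i$ is skew-adjoint for the weight $\prod|\xi_i-\xi_j|^\beta$ \cite{Ros}. Integration by parts shows that the symmetric series $\Phi(y)=\langle\mathcal E(\xi,y)\rangle_q$ satisfies
\[
\theta\,\partial_i\Phi=y_i\Phi+\theta q\,\mathcal D_i^2\Phi,\qquad \partial_i\Phi(0)=\langle\xi_i\rangle_q .
\]
Together with $\Phi(0)=1$, this system determines $\Phi$ order by order in $q$. Put $\hbar=8q^2$ and $x_i=1-4qy_i/\theta$. By \eqref{eq:dunkl}, the function $e^{\sum y_i/2q}\Theta$ solves the same system. Its logarithmic derivatives $\frac1{2q}+4q\mathcal W_1(x_i)$ are power series in $q$ and $y$. Hence
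\[
\langle\xi_1\rangle_q=\frac1{2q}+4q\sum_g\hbar^{2g-1}W^{\hbar N}_{g,1}(1).
\]
Two ordinary integrations by parts and \eqref{eq:LC} give
\[
N\langle\xi_1\rangle_q=q\langle p_2\rangle_q=q\big(N^2+bN+q\langle p_3\rangle_q\big),\qquad
q\langle p_3\rangle_q=\sum_{n,g}T_b(n,g)q^{2n}N^{n+2-2g}.
\]
Comparing coefficients gives $\mathcal G_\chi(M)=4W^M_{g,1}(1)$, which is \eqref{eq:GM}.
\end{proof}

\section{The linear recursion and its asymptotics}\label{sec:asym}

Constants $C,c$ depend only on $\theta$, on $u$, and on the exponent $\gamma$ introduced below. They are locally uniform in $\theta\in(0,1)$ and in $u\in(0,1)$. Let $\mathbb S=\{0<\Rea t<h\}$ if $u>0$, and $\mathbb S=\{\Rea t>0\}$ if $u=0$. For $t\in\mathbb S$ we write $\tau=\Rea t$ and
\[
\sigma_t(L)=2\sinh(tL),\qquad \Pi_t(\bL)=\prod_j\sigma_t(L_j),\qquad \Lambda(t)=1-\frac u{1-t^2}.
\]
Note that $|\sigma_t|\le|t/\tau|\,\sigma_\tau$. We let $\bL^{(i)}$ be $\bL$ with $L_i$ replaced by $L_i/2$.

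\subsection{The moment recursion}

For stable $(g,m)$ put $\kappa_\chi(L_1,\dots,L_m)=\theta^{2g-1}v_{g,m}$. Define the moments
\[
\psi_\chi(\bL)=\sum_{\pi}\ \sum_{\chi_I\ge1,\ \sum\chi_I=\chi}\ \prod_{I\in\pi}\kappa_{\chi_I}(\bL_I),
\]
where $\pi$ runs over the set partitions of $\{1,\dots,m\}$. They vanish for $m>3\chi$. If $\theta=1$, they also vanish unless $m\equiv\chi\pmod2$. In that case every statement about $\psi_\chi$ is restricted to this parity class, which the recursion below preserves.

Apply \eqref{eq:v} to the block containing $L_i$. For $\chi\ge1$ this gives $(1-K_i)\psi_{\chi+1}=\cT_i\psi_\chi$, where
\begin{align*}
\cT_1\varphi(L,J)={}&\sum_{j\ge2}L_j\int B(L,L_j,\ell)\varphi(\ell,J\setminus L_j)\dd\ell
+\frac\theta2\iint(L-\ell-\ell')_+\varphi(\ell,\ell',J)\dd\ell\dd\ell'\\
&+\nu\int_0^LD(L,\ell)\varphi(\ell,J)\dd\ell+\sum_{I\subsetneq J,\ |I|\le2}\rho(L,I)\,\varphi(J\setminus I),
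\end{align*}
and $\cT_i$ is defined likewise. Here $\rho=\theta^{2g-1}\rho_{g,|I|+1}$ accounts for the blocks with $\chi_I=1$. The quadratic terms of \eqref{eq:v} have become part of the second term.

Let $\bar K$ and $\bar\cT$ be the averages of $K_i$ and $\cT_i$ over $1\le i\le m$. We have $(1-\bar K)\Pi_t=\Lambda(t)\Pi_t$, and $\Lambda>0$ on the real points of $\mathbb S$. So $(1-\bar K)^{-1}=\sum_k\bar K^k$ is a positive operator on functions bounded by a multiple of some $\Pi_\tau$. Thus
\[
\psi_{\chi+1}=\cP\psi_\chi,\qquad \cP=(1-\bar K)^{-1}\bar\cT .
\]
The operator $\cP$ is linear, positive and independent of $\chi$.

For a sequence $w_m\ge0$, with $w_m=0$ for $m\le0$, put
\[
\bar w_m=w_{m+1}+w_m+mw_{m-1}+mw_{m-2}+m^2w_{m-3}.
\]
We regard $w$ as a function of the number of variables.

\begin{lemma}\label{lem:product}
Let $\partial_j$ denote the $t$-derivative applied to the $j$-th factor of $\Pi_t$. Then
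\[
\cT_i(w\Pi_t)=\frac1{2t^2}\Big[w_{m-1}\sum_{j\ne i}\partial_j+(\theta w_{m+1}+\nu w_m)\partial_i+2\nu w_m\hat\mu(t)-\frac{3\theta w_{m+1}}t\Big]\Pi_t+\mathrm{Err}_i,
\]
where $|\mathrm{Err}_i|\le C\bar w_m\tau^{-3}|t/\tau|^m\,\Pi_\tau(\bL^{(i)})$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_t$. Convolving $\sigma$ with $L$ gives $(\sigma(L)-2tL)/t^2$. Therefore
\begin{align*}
L'\int B(L,L',\ell)\sigma(\ell)\dd\ell&=\frac{\sigma(L)\,\partial_t\sigma(L')}{2t^2}-\frac{2LL'}t,\\
\iint(L-\ell-\ell')_+\sigma(\ell)\sigma(\ell')\dd\ell\dd\ell'&=\frac{\partial_t\sigma(L)}{t^2}-\frac{3\sigma(L)}{t^3}+\frac{4L}{t^2},\\
\int_0^LD(L,\ell)\sigma(\ell)\dd\ell&=\frac{\partial_t\sigma(L)}{2t^2}+\frac{\hat\mu(t)\sigma(L)}{t^2}+O\Big(\frac L{\tau^2}+\frac{L^2}\tau\Big).
\end{align*}
The last line uses $L\sigma=\partial_t\sigma-2Le^{-tL}$, the bound $|e^{-r\,\cdot}*\sigma-\sigma/(t+r)|\le2L$ for $r>0$, and the fact that $\tau\le1$ when $u>0$. By \eqref{eq:rho}, we have $\rho\le C\tau^{-3}\prod\tau L_j(1+\tau L_j)^2$, the product being over the arguments of $\rho$. It remains to use $\tau L(1+\tau L)^2\le C\sigma_\tau(L/2)$.
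\end{proof}

\begin{lemma}[A crude bound]\label{lem:crude}
For all $\chi,m\ge1$ and all $\tau>0$ with $2\tau\in\mathbb S$, we have $\psi_\chi\le C^\chi(\chi!)^2\tau^{-3\chi}\Pi_\tau$.
\end{lemma}

\begin{proof}
The case $\chi=1$ follows from the bound on $\rho$ just used. By Lemma~\ref{lem:product}, $\cT_1\Pi_\tau\le C\tau^{-3}(\tau|\bL|+m^2)\Pi_\tau$. Apply the induction hypothesis with $\tau'=\tau\chi/(\chi+1)$. Since $\Pi_{\tau'}\le e^{-(\tau-\tau')|\bL|}\Pi_\tau$, we have $\tau|\bL|\Pi_{\tau'}\le(\chi+1)\Pi_\tau$. We may assume $m\le3(\chi+1)$, and $(1-K_1)^{-1}\Pi_\tau\le C\Pi_\tau$. So each step costs a factor $C(\chi+1)^2\tau^{-3}$.
\end{proof}

\subsection{The one-eigenvalue integral}

Define
\[
A(t)=\int_0^t2s^2\Lambda(s)\dd s,\qquad S(t)=t^{3\nu-1}\Big(\frac{t+h}{t+1}\Big)^{2\nu},\qquad
f_\chi=\Gamma(\chi+\nu)\,S\,A^{-\chi-\nu},
\]
and
\[
\Psi[f](\bL)=\frac1{2\pi\ii}\int_{\Rea t=\tau}f(t)\Pi_t(\bL)\dd t,\qquad \Psi_\chi=\Psi[f_\chi],\qquad
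\Delta_\chi=\frac{\Psi[f_\chi/\Lambda]}{\chi-\theta}.
\]
One may think of $t^2$ as the position of an escaped eigenvalue and of $A$ as its potential. On the real points of $\mathbb S$ we have $A\asymp t^3$ and $S\asymp t^{3\nu-1}$. For $u=0$,
\begin{equation}\label{eq:f0}
f_\chi(t)=\Gamma(\chi+\nu)(3/2)^{\chi+\nu}\,t^{-3\chi-1}.
\end{equation}

Call $P$ a \emph{positive transform} if $P(t)=\int_{\mathbb R}e^{ts}\pi(\mathrm ds)$ on $\mathbb S$ for some measure $\pi\ge0$. Then $|P(t)|\le P(\tau)$, and for $d>1$,
\begin{equation}\label{eq:pos}
\frac1{2\pi\ii}\int_{\Rea t=\tau}t^{-d}P(t)\dd t=\frac1{\Gamma(d)}\int s_+^{d-1}\pi(\mathrm ds)\ge0 .
\end{equation}
Sums and products of positive transforms are positive transforms. The following functions are examples.
\begin{itemize}
\item $1/t$, $\cosh(tL)$, $\sigma_t(L)/t$ and $(\sigma_t(L)-\sigma_t(L/2))/t$.
\item $u/(1-s^2t^2)$ for $s\in[0,1]$, and hence $1/\Lambda-1$ and $(\Lambda(t/2)-\Lambda(t))/t^2$.
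\item All positive powers of $t^3/A$, because $A=\frac23t^3\big(1-3u\int_0^1\frac{s^2\dd s}{1-s^2t^2}\big)$.
\item All positive powers of $\frac{t+h}{t(t+1)}$, because $\frac1t+\frac1{t+1}-\frac1{t+h}$ is completely monotone.
\end{itemize}
It follows that $t^{3\chi-1}f_\chi$ is a positive transform. Put
\[
F(t)=f_\chi(t)\Pi_t(\bL),\qquad H_\chi(\tau,\bL)=\chi^{-1/2}\tau F(\tau).
\]

\begin{lemma}\label{lem:saddle}
Let $\chi$ be large and $1\le m\le2\chi+10$.
\begin{enumerate}
\item[(i)] Fix $p$. If a function is $O(|t/\tau|^{p+m-3\chi}F(\tau))$ on the line $\Rea t=\tau$, then its integral over this line is $O(H_\chi(\tau,\bL))$. In particular $\Psi_\chi\le CH_\chi(\tau,\bL)$ for all real $\tau\in\mathbb S$.
\item[(ii)] $F$ has a real critical point $\tau_0\in\mathbb S$, and $\Psi_\chi(\bL)\ge cH_\chi(\tau_0,\bL)$.
\item[(iii)] $\Psi_\chi/\chi\le\Delta_\chi\le C\Psi_\chi/(\sqrt\chi+m)$. If $u=0$, then $\Delta_\chi\le C\Psi_\chi/\chi$.
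\item[(iv)] $\psi_\chi\le C^\chi\chi!\,\Psi_\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $3\chi-m-p\ge\chi/2$.

(ii) Since $\tau S'/S\ge-1$ and $y\coth y>1$, we have
\begin{equation}\label{eq:crit}
\frac{\tau F'}F=-(\chi+\nu)\frac{2\tau^3\Lambda}A+\frac{\tau S'}S+\sum_j\tau L_j\coth(\tau L_j)>m-1-(\chi+\nu)\frac{2\tau^3\Lambda}A .
\end{equation}
The middle expression is negative near $0$. It is positive at $\tau=h$ if $u>0$, and near infinity if $u=0$. So $\tau_0$ exists. Since $\log\sigma_\tau$ is concave in $\tau$, we also have $(\log F)''\le C\chi/\tau^2$.

Write $F=t^{-d}P$ with $d=3\chi-1-m$ and $P$ a positive transform. Let $Y/\tau_0$ have the law $e^{\tau_0s}\pi(\mathrm ds)/P(\tau_0)$. Then $\E Y=d$ and $\operatorname{Var}Y\le C\chi$. By \eqref{eq:pos},
\[
\Psi_\chi=\tau_0F(\tau_0)\,\E\big[Y_+^{d-1}e^{-Y}/\Gamma(d)\big].
\]
The Gamma density is at least $c\chi^{-1/2}$ within distance $C\sqrt\chi$ of $d$. So Chebyshev's inequality gives the claim.

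(iii) The lower bound follows from \eqref{eq:pos}, and the case $u=0$ is immediate. For $u>0$ take $\tau=\min(\tau_0,h-\chi^{-1/2})$. Then $\Lambda(\tau)\ge c\chi^{-1/2}$, and $\Lambda(\tau)\ge\Lambda(\tau_0)\ge c(m-1)/\chi$ by \eqref{eq:crit}. The bound on $(\log F)''$ gives $F(\tau)\le CF(\tau_0)$. Now apply (i) and (ii).

(iv) Use Lemma~\ref{lem:crude} at $\tau_0/2$, together with (ii).
\end{proof}

\subsection{One step of the recursion}

We need three auxiliary objects. The first is the birth and death chain on $\{1,2,\dots\}$ with transition operator
\[
(Qw)_m=\Big(1-\frac1m\Big)w_{m-1}+\frac\nu mw_m+\frac\theta mw_{m+1}.
\]
The second is $\Psi^\bullet[f](\bL)=\sum_j\Psi[f](\bL^{(j)})$, with $\Psi^\bullet_\chi=\Psi^\bullet[f_\chi]$. It measures the presence of short boundaries, and $0\le\Psi^\bullet_\chi\le m\Psi_\chi$ by \eqref{eq:pos}. The third is
\[
G(t)=\int_0^t\frac{2s^2(1-\Lambda(s)/h^2)}{A(s)}\dd s=\frac{2u}{h^2}\int_0^t\frac{s^4\dd s}{(1-s^2)A(s)}.
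\]
The function $G/t^2$ is a positive transform, and $G$ is bounded on the real points of $\mathbb S$. Hence $0\le\Psi[f_\chi G]\le C\Psi_\chi$.

\begin{proposition}\label{prop:step}
For large $\chi$ and $m\le2\chi+8$,
\begin{align}
|\cP(w\Psi_\chi)-(Qw)_m\Psi_{\chi+1}|&\le C\bar w_m\Delta_{\chi+1},\label{E0}\\
|\cP\Psi_\chi-\Psi_{\chi+1}|&\le Cm\chi^{-1/2}\Psi^\bullet_{\chi+1},\label{E1}\\
\cP\Psi[f_\chi G]&\le\Psi[f_{\chi+1}G]-\Delta_{\chi+1}+C\chi^{-1}\Psi_{\chi+1}+Cm\chi^{-1/2}\Psi^\bullet_{\chi+1},\label{E2}\\
\cP\Psi^\bullet_\chi&\le(1-1/m)\Psi^\bullet_{\chi+1}+Cm^3\Delta_{\chi+1}.\label{E3}
\end{align}
\end{proposition}

\begin{proof}
For $w\equiv1$, the main term in Lemma~\ref{lem:product} is $S^{-1}\partial_t(S\Pi_t/2t^2)$, because $S'/S=(2-3\theta)/t+2\nu\hat\mu$. Integrating by parts against an amplitude $f$ replaces $f$ by
\[
\mathcal Lf=-\frac S{2t^2}\Big(\frac fS\Big)' .
\]
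We have
\[
\mathcal Lf_\chi=\Lambda f_{\chi+1},\qquad
\mathcal L(f_\chi G)=\Lambda Gf_{\chi+1}-\frac{1-\Lambda/h^2}{\chi+\nu}f_{\chi+1}.
\]
For general $w$, the main term averaged over $i$ is $(Qw)_m$ times the one above, plus a term of size $C(w_m+w_{m+1})\tau^{-3}|\Pi_t|$.

Each error term is holomorphic in $t$, so it can be integrated on a line of its own. On the real axis, $\tau^{-3}f_\chi\le Cf_{\chi+1}/\chi$. Apply Lemma~\ref{lem:saddle} at level $\chi+1$, on the line through the critical point for $\bL$ or for $\bL^{(i)}$. This gives
\begin{align*}
\bar\cT(w\Psi_\chi)&=(Qw)_m\Psi[\Lambda f_{\chi+1}]+O(\bar w_m\chi^{-1}\Psi_{\chi+1}),\\
\bar\cT\Psi[f]&=\Psi[\mathcal Lf]+O(m\chi^{-1}\Psi^\bullet_{\chi+1})\qquad\text{for }f=f_\chi\text{ and }f=f_\chi G .
\end{align*}
Next we apply $(1-\bar K)^{-1}$. It maps $\Psi[f]$ to $\Psi[f/\Lambda]$. Moreover,
\[
(1-\bar K)\Psi^\bullet[f]=\Psi^\bullet[\Lambda f]+\tfrac1m\Psi^\bullet\big[(\Lambda(t/2)-\Lambda(t))f\big].
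\]
By \eqref{eq:pos} this implies
\begin{equation}\label{eq:inv}
(1-\bar K)^{-1}\Psi^\bullet[\Lambda f]\le\Psi^\bullet[f]\qquad\text{for }f=f_{\chi+1}\text{ and }f=f_{\chi+1}/\Lambda .
\end{equation}
Together with Lemma~\ref{lem:saddle}(iii), used at the points $\bL^{(j)}$, this proves \eqref{E0}--\eqref{E2}.

For \eqref{E3}, expand $\cT_i\Psi^\bullet_\chi$ according to which argument is halved. Suppose first that it is an integration variable. We have
\begin{align*}
L'\int B(L,L',\ell)\sigma_\tau(\ell/2)\dd\ell&\le C\tau^{-3}\sigma_\tau(L)\sigma_\tau(L'),\\
\iint(L-\ell-\ell')_+\sigma_\tau(\ell/2)\sigma_\tau(\ell')\dd\ell\dd\ell'+\int_0^LD(L,\ell)\sigma_\tau(\ell/2)\dd\ell&\le C\tau^{-3}\sigma_\tau(L).
\end{align*}
These follow from the first identity in the proof of Lemma~\ref{lem:product}, from $\sigma_\tau(L-\ell)\le e^{-\tau\ell}\sigma_\tau(L)$, and from $D\le L(L-\ell)$. So such terms contribute $O(m\chi^{-1}\Psi_{\chi+1})$.

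Suppose instead that the halved argument is $L_j$ with $j\ne i$. Then $\cT_i$ acts on the other $m-1$ variables, with amplitude $f_\chi\sigma_t(L_j/2)$. We have
\[
\mathcal L\big(f_\chi\sigma_t(L_j/2)\big)=\Lambda f_{\chi+1}\sigma_t(L_j/2)-\frac{L_j\cosh(tL_j/2)}{2t^2}f_\chi .
\]
The subtracted term has a nonnegative integral by \eqref{eq:pos}, and the errors are $O(m^2\chi^{-1}\Psi_{\chi+1})$. Each $j$ occurs for $m-1$ values of $i$. Hence
\[
\bar\cT\Psi^\bullet_\chi\le(1-1/m)\Psi^\bullet[\Lambda f_{\chi+1}]+Cm^3\chi^{-1}\Psi_{\chi+1},
\]
and \eqref{eq:inv} finishes the proof.
\end{proof}

\subsection{A uniform comparison estimate}

The errors in \eqref{E0} are not summable in $\chi$. However, \eqref{E1} shows that errors arise only from short boundaries, and \eqref{E3} shows that these are created rarely and removed quickly. We combine these facts in one barrier. Fix $\gamma\in(0,\frac1{20}]$, put $\Omega_m=(m!)^{2/3}$ and $\omega_\chi=\Omega_me^{-\chi^\gamma}$, and define
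\[
Z_\chi=\chi^{-\gamma}\big(\Psi[f_\chi G]-C_0\Psi_\chi\big)+\chi^{-1/3}\Psi^\bullet_\chi+\omega_\chi\Psi_\chi .
\]
It satisfies
\begin{equation}\label{eq:Zsize}
(\omega_\chi-C_0\chi^{-\gamma})\Psi_\chi\le Z_\chi\le(\omega_\chi+C\chi^{-\gamma}+m\chi^{-1/3})\Psi_\chi .
\end{equation}

\begin{lemma}\label{lem:barrier}
For a suitable constant $C_0$, all large $\chi$ and $m\le2\chi+8$,
\[
Z_{\chi+1}-\cP Z_\chi\ge|\cP\Psi_\chi-\Psi_{\chi+1}|.
\]
\end{lemma}

\begin{proof}
Write $\Psi,\Psi^\bullet,\Delta$ for the functions at level $\chi+1$. We treat the three parts of $Z_\chi$ in turn.

Since $\chi^{-\gamma}-(\chi+1)^{-\gamma}\asymp\chi^{-1-\gamma}$, a large $C_0$ absorbs both the term $C\chi^{-1}\Psi$ in \eqref{E2} and the decrease of the coefficient of $\Psi[f_\chi G]$. By \eqref{E1} and \eqref{E2}, the first part therefore contributes at least $\chi^{-\gamma}\Delta-Cm\chi^{-1/2}\Psi^\bullet$ to the left side.

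By \eqref{E3}, the second part contributes at least $\chi^{-1/3}[(\frac1m-\frac1\chi)\Psi^\bullet-Cm^3\Delta]$.

For the third part, note that
\begin{equation}\label{eq:drift}
(Q\Omega)_m\le\tfrac14\Omega_m+C,\qquad \bar\Omega_m\le Cm^{2/3}\Omega_m .
\end{equation}
By \eqref{E0} and Lemma~\ref{lem:saddle}(iii), we get $\cP(\Omega\Psi_\chi)\le(\frac13\Omega_m+C)\Psi$. So the third part contributes at least $e^{-\chi^\gamma}(\frac12\Omega_m-C)\Psi$.

Using \eqref{E1} for the right side, it remains to check that
\[
\Big[\chi^{-\gamma}-Cm^3\chi^{-1/3}\Big]\Delta+\Big[\chi^{-1/3}\Big(\frac1m-\frac1\chi\Big)-Cm\chi^{-1/2}\Big]\Psi^\bullet+e^{-\chi^\gamma}\Big[\frac{\Omega_m}2-C\Big]\Psi\ge0 .
\]
Let $m\le\chi^\gamma$. The first bracket is at least $\frac12\chi^{-\gamma}$ and the second is positive. The first term dominates $Ce^{-\chi^\gamma}\Psi$, because $\Delta\ge\Psi/(\chi+1)$. Now let $m>\chi^\gamma$. The first two terms are at least $-Cm^3\Psi$, while $e^{-\chi^\gamma}\Omega_m\ge e^{-m}\Omega_m\gg m^3$.
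\end{proof}

\begin{proposition}[Comparison]\label{prop:comp}
There is $\chi_0$ with the following property. Let $r\in\mathbb R$, $C_1\ge|r|+1$, $C_2\ge0$ and
\[
U^\pm_\chi=r\Psi_\chi\pm\big(C_1Z_\chi+C_2(\Psi_{\chi-1}+Z_{\chi-1})\big).
\]
If $\psi_\chi\le U^+_\chi$ for all $m\le2\chi$ at one level $\chi\ge\chi_0$, then the same holds at all higher levels. The same is true of the inequality $\psi_\chi\ge U^-_\chi$.
\end{proposition}

\begin{proof}
For $2\chi<m\le2\chi+3$ we have $\omega_\chi\ge(\chi!)^{4/3}e^{-\chi}$. By \eqref{eq:Zsize} and Lemma~\ref{lem:saddle}(iv), $U^-_\chi\le0\le\psi_\chi\le U^+_\chi$ for such $m$. So the assumed inequality holds for all $m\le2\chi+3$, and these are all the values that enter $\cP$ for $m\le2\chi+2$. Lemma~\ref{lem:barrier}, applied at levels $\chi$ and $\chi-1$, gives $\cP U^+_\chi\le U^+_{\chi+1}$ and $\cP U^-_\chi\ge U^-_{\chi+1}$. Since $\cP$ is positive, the claim follows by induction.
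\end{proof}

Start at level $\chi_0$ with $r$ large, $C_1=r+1$ and $C_2=0$. Lemma~\ref{lem:saddle}(iv) and \eqref{eq:Zsize} verify the hypothesis, and we obtain
\begin{equation}\label{eq:apriori}
\psi_\chi\le C(1+\omega_\chi)\Psi_\chi\qquad(\chi\ge\chi_0,\ m\le2\chi).
\end{equation}
With $\gamma=\frac1{20}$ this gives $\psi_\chi\le C\Psi_\chi$ for $m\le\chi^{1/21}$.

\section{Identification of the limit}\label{sec:ident}

In this section $u=0$.

\begin{proposition}\label{prop:airy}
As $\chi\to\infty$, we have $\psi_\chi/\Psi_\chi\to\fc$ uniformly in $m\le\chi^{1/30}$ and $\bL$.
\end{proposition}

\begin{proof}
\emph{Step 1: the ratio is nearly constant.} For $m=1$ the ratio is a number $r_\chi$, by homogeneity. Let $k=\lfloor\chi^{1/22}\rfloor$. On the levels between $\chi-5k$ and $\chi$, and for $m\le3k$, the ratio is bounded. Let $w^+_\chi(m)$ and $w^-_\chi(m)$ be its supremum and infimum over $\bL$. In this range, \eqref{E0} and Lemma~\ref{lem:saddle}(iii) give
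\[
w^+_{\chi+1}\le Qw^+_\chi+Ck^2/\chi,\qquad w^-_{\chi+1}\ge Qw^-_\chi-Ck^2/\chi .
\]
Let $\zeta\ge1$ be the first positive time at which the chain $Q$ visits $1$. The chain is irreducible and satisfies the drift condition \eqref{eq:drift}, so $\mathbb P_m(\zeta>k)\le C\Omega_me^{-ck}$. Iterating the two inequalities up to time $\min(\zeta,k)$, we get
\begin{equation}\label{eq:renew}
\psi_\chi/\Psi_\chi=\E_m[r_{\chi-\zeta};\,\zeta\le k]+O(\chi^{-1/2})\qquad(m\le\chi^{1/30}).
\end{equation}
For $m=1$ this is a renewal equation. Iterate it from a level $\chi'\in[\chi-k,\chi]$ until the level first drops below $\chi-3k$. The total error is $O(k\chi^{-1/2})$. Under $\mathbb P_1$, the law of $\zeta$ has span $1$ if $\theta<1$, and span $2$ if $\theta=1$. By the renewal theorem, the law of the overshoot converges to a limit that does not depend on $\chi'$ (for $\theta=1$ only odd $\chi'$ occur). So the numbers $r_{\chi'}$ differ from each other by $o(1)$. By \eqref{eq:renew}, there is a bounded sequence $\bar r_\chi$ with $\psi_\chi/\Psi_\chi=\bar r_\chi+o(1)$ uniformly for $m\le\chi^{1/30}$.

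\emph{Step 2: the constant.} Since $\theta^{\chi+1}v_{g,m}=\theta^m\kappa_\chi$, the sum rule \eqref{eq:sumrule} says that
\begin{equation}\label{eq:sr}
\sum_m\frac{\theta^m}{m!}\int\psi_\chi(\bL)\prod_j\frac{e^{-L_j}\dd L_j}{L_j}\sim\frac{\Gamma(\chi)}{2\pi}\Big(\frac32\Big)^\chi .
\end{equation}
By Lemma~\ref{lem:crude}, the terms with $m>2\chi$ contribute $O(C^\chi)$. If $\psi_\chi$ is replaced by $\Psi_\chi$, the $m$-th term becomes
\[
\frac1{2\pi\ii}\int_{\Rea t=1-1/\chi}f_\chi(t)\,\frac1{m!}\Big(\theta\log\frac{1+t}{1-t}\Big)^m\dd t .
\]
By \eqref{eq:f0}, this is at most $C\chi!\,(3/2)^\chi(C\log\chi)^m/m!$. The sum of these bounds over $m>\chi^{1/30}$ is negligible, even after multiplication by the factor $1+\Omega_m$ allowed by \eqref{eq:apriori}. So for $\theta<1$ the left side of \eqref{eq:sr} equals, up to a negligible error, $\bar r_\chi+o(1)$ times
\[
\frac1{2\pi\ii}\int f_\chi(t)\Big(\frac{1+t}{1-t}\Big)^\theta\dd t
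=\frac{\sin\pi\theta}\pi\int_1^\infty f_\chi(t)\Big(\frac{t+1}{t-1}\Big)^\theta\dd t
\sim\Gamma(\chi)\Big(\frac32\Big)^\chi\frac{2^{2\theta-1}}{\Gamma(\theta)} .
\]
Thus $\bar r_\chi\to\Gamma(\theta)/(4^\theta\pi)$.

For $\theta=1$ only $m\equiv\chi$ occurs, so $\frac{1+t}{1-t}$ is replaced by $\frac12\big(\frac{1+t}{1-t}\pm\frac{1-t}{1+t}\big)$. The second summand integrates to zero, and the first gives the residue $f_\chi(1)$. Thus $\bar r_\chi\to1/2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
We have $\sigma_t(L)=2tL\,\E e^{tU_1L}$. By \eqref{eq:f0} and \eqref{eq:pos}, the right side in the theorem is $\fc\theta^{1-2g}\Psi_\chi/\prod L_j$. By Proposition~\ref{prop:airy}, it remains to show that $\psi_\chi-\kappa_\chi=o(\Psi_\chi)$. We have
\[
0\le\psi_\chi-\kappa_\chi\le\sum_{1\le j\le\chi/2}\ \sum_{\varnothing\ne I\subsetneq\{1,\dots,m\}}\psi_j(\bL_I)\,\psi_{\chi-j}(\bL_{I^c}).
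\]
We estimate every factor at the critical point $\tau_0$ for $(\chi,\bL)$.

For $j>\chi^{1/3}$, apply \eqref{eq:apriori} and Lemma~\ref{lem:saddle} to both factors. These terms contribute at most $2^m\chi^C\sum_j\binom\chi j^{-1}\Psi_\chi=o(\Psi_\chi)$.

For $j\le\chi^{1/3}$, apply Lemma~\ref{lem:crude} to the first factor instead, and recall that $|I|\le3j$. These terms contribute at most $\sum_j(Cj^2m^3/\chi)^j\,\Psi_\chi=o(\Psi_\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \eqref{eq:f0}, $\Psi_\chi$ is the constant $\Gamma(\chi+\nu)(3/2)^{\chi+\nu}/(3\chi)!$ times
\[
\sum_{\epsilon\in\{\pm1\}^m}\epsilon_1\cdots\epsilon_m\Big(\sum_j\epsilon_jL_j\Big)_+^{3\chi}.
\]
Insert Theorem~\ref{thm:vol} into Proposition~\ref{prop:trumpet}, and note that $e^{-L^2/4s_j}/\sqrt{\pi s_j}$ is the density of $|X_j|$. This gives the first claim.

The variables $X_j-s_j|\bs|^{-1}\sum X_i$ are independent of $\sum X_i$. After weighting by $(\sum X_i)_+^{3\chi}$, all $X_j$ are therefore positive with probability tending to one. This gives the second claim.

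Finally put $y=(1+b)/b$ and $x=(1+b)/b^2=y(y-1)$. The polynomial $\sum_i\mathbf B^{\rm conn}_{m-1+i,2g-2i}\,x^i$ is asymptotic to $y^{2g}\Gamma(\chi+\nu)$, times a continuous positive function of $b$, times a factor independent of $b$. This holds locally uniformly in $b>0$. Replacing $x$ by $xe^{s/\sqrt g}$ shows that the moment generating functions of the normalized cycle rank converge. The mean and the variance are $2g$ times the first two derivatives of $\log y$ with respect to $\log x$.
\end{proof}

\section{High genus triangulations}\label{sec:tri}

Now let $u$ range over a compact subset of $(0,1)$. All estimates below are uniform in $u$. We first show that the constant is the same as at $u=0$. The idea is that the comparison can be started at a fixed level, where long boundaries do not feel $u$.

\begin{proposition}\label{prop:transfer}
For $m=1$, we have $\psi^u_\chi(L)/\Psi^u_\chi(L)\to\fc$ as $\chi\to\infty$, uniformly in $L>0$.
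\end{proposition}

\begin{proof}
Take $\gamma=\frac1{30}$ and $\varepsilon\in(0,1)$. By \eqref{eq:apriori}, there is a constant $C_1\ge\fc+4$ such that, for all large $\chi$,
\[
|\psi^u_\chi-\fc\Psi^u_\chi|\le C_1\omega_\chi\Psi^u_\chi\qquad(\chi^\gamma<m\le2\chi).
\]
By Proposition~\ref{prop:airy}, we can fix a large $\chi_1$ such that $C_0C_1\chi_1^{-\gamma}\le\varepsilon$ and $|\psi^0_{\chi_1}/\Psi^0_{\chi_1}-\fc|\le\varepsilon$ for $m\le\chi_1^\gamma$.

Consider such an $m$ and let $|\bL|\to\infty$. By Lemma~\ref{lem:large},
\[
\psi^u_{\chi_1}=h^{-2\chi_1}\psi^0_{\chi_1}+o\Big(|\bL|^{3\chi_1-m}\prod L_j\Big).
\]
The same relation holds for $\Psi_{\chi_1}$. To see this, substitute $t\to t/|\bL|$, use $f^u_\chi(t)\sim h^{-2\chi}f^0_\chi(t)$ as $t\to0$, and apply dominated convergence. Also $\Psi^0_{\chi_1}\asymp|\bL|^{3\chi_1-m}\prod L_j$. Hence $|\psi^u_{\chi_1}/\Psi^u_{\chi_1}-\fc|\le2\varepsilon$ for large $|\bL|$.

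For bounded $|\bL|$, the functions $\psi^u_{\chi_1}$ and $\Psi^u_{\chi_1}$ are $O(\prod L_j)$, whereas $\Psi^u_{\chi_1-1}\ge c\prod L_j$ by Lemma~\ref{lem:saddle}(ii). Altogether, for some $C_\varepsilon$ and all $m\le2\chi_1$,
\[
|\psi^u_{\chi_1}-\fc\Psi^u_{\chi_1}|\le(2\varepsilon+C_1\omega_{\chi_1})\Psi^u_{\chi_1}+C_\varepsilon\Psi^u_{\chi_1-1}.
\]
By \eqref{eq:Zsize}, Proposition~\ref{prop:comp} applies from level $\chi_1$, with $r=\fc\pm3\varepsilon$ and $C_2=2C_\varepsilon$.

Now take $m=1$ and let $\chi\to\infty$. Then $Z_\chi=o(\Psi_\chi)$. Since $f_{\chi-1}\le Cf_\chi/\chi$ on $(0,h)$, Lemma~\ref{lem:saddle} gives $\Psi_{\chi-1}\le C\Psi_\chi/\chi$. So the ratio is eventually within $4\varepsilon$ of $\fc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Here $\chi=2g-1$. As $u$ runs over $[0,1)$, the parameter $M=2u(1+2u)^{-3/2}=8\lambda$ increases over $[0,2/3^{3/2})$. We have
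\[
a^{-1}=(1-Ma^{-1})^{-1/2},\qquad u=\tfrac12Ma^{-3}.
\]
So $a^{-1}$ and $u$ are power series in $M$ with nonnegative coefficients. They converge on this interval by Pringsheim's theorem. By Lemma~\ref{lem:large}, identity \eqref{eq:GM} holds for all these $M$. Moreover, $\mathcal G_\chi$ is $a^{-3\chi}$ times a series with nonnegative coefficients. Since $a^{-1}=1+M/2+\cdots$, it follows that
\begin{equation}\label{eq:char}
|\mathcal G_\chi(Me^{\ii\phi})|\le e^{-c\chi\phi^2}\,\mathcal G_\chi(M)\qquad(|\phi|\le\pi).
\end{equation}

For $m=1$ we have $v_{g,1}=\theta^{-\chi}\psi_\chi$. So \eqref{eq:GM} and Proposition~\ref{prop:transfer} give
\[
\mathcal G_\chi(M)\sim\frac{2\fc}{a^2(2\theta a^3)^\chi}\cdot\frac1{2\pi\ii}\int_{\Rea t=h}f_\chi(t)\frac{2t}{1-t^2}\dd t .
\]
The integrand is holomorphic up to and across this line, and $|A(t)|\ge|t/h|^3A(h)$ on it. We have $A(h)=A_*$, $A'(h)=0$ and $A''(h)=-4h^3/u$. Laplace's method yields
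\begin{equation}\label{eq:Gasym}
\mathcal G_\chi(M)\sim\fc\sqrt{\frac2{\pi uh\chi}}\;\frac{S(h)A_*^{1/2-\nu}}{a^2}\;\Gamma(\chi+\nu)\,(\theta\mathcal A)^{-\chi},\qquad \mathcal A=2a^3A_* .
\end{equation}
Using $a^{-2}=3-2h^2$, one computes $\mathrm dM/\mathrm dh=-4a^5h^3$ and $\mathrm d\mathcal A/\mathrm dM=-2\artanh h$. Therefore
\[
\mathfrak m:=-M\partial_M\log\mathcal A=\frac{2h(3-2h^2)}{3A_*}-1,\qquad
M\partial_M\mathfrak m=\mathfrak m(1+\mathfrak m)-\frac{u(3-2h^2)}{h^3A_*}.
\]

Let $X$ be the integer random variable with generating function $\mathcal G_\chi(Mx)/\mathcal G_\chi(M)$. By \eqref{eq:Gasym}, the moment generating function of $(X-\chi\mathfrak m)/\sqrt\chi$ converges to that of a centered Gaussian law with variance $M\partial_M\mathfrak m$. By \eqref{eq:char}, this variance is positive. So $\mathfrak m$ increases with $M$, and its limits at $h=1$ and $h=0$ are $0$ and $\infty$. Equation \eqref{eq:h} says that $\chi\mathfrak m=n-\chi$. It therefore has a unique solution, which stays in a compact subset of $(0,1)$, and there $M\partial_M\mathfrak m=\varsigma^2$.

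Fourier inversion, with \eqref{eq:char} as the dominating bound, gives $\mathbb P(X=n-\chi)\sim(2\pi\chi\varsigma^2)^{-1/2}$. Hence
\[
T_b(n,g)\sim\frac{8^nM^{\chi-n}\,\mathcal G_\chi(M)}{\sqrt{2\pi\chi}\,\varsigma}.
\]
It remains to substitute \eqref{eq:Gasym} and to use
\[
M=8\lambda,\qquad \frac M{\mathcal A}=\frac u{A_*},\qquad S(h)=\frac1h\Big(\frac{4h^5}{(1+h)^2}\Big)^\nu,\qquad \frac{\Gamma(\chi+\nu)}\chi\sim\Gamma(\chi-\theta).\qedhere
\]
\end{proof}

\end{document}
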